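# The Main Gap for Universal Theories of Arbitrary Cardinality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that Shelah's Main Gap theorem holds for universal first-order theories in languages of any cardinality. Either such a theory $T$ has $2^\lambda$ models in every power $\lambda>2^{|T|}$, or each of its infinite models is generated by a well-founded independent tree of elementary submodels of power at most $|T|$. The dividing lines are superstability, NDOP and shallowness. Without universality the classical criterion fails: there is a complete theory of power $\aleph_1$ that is superstable and shallow, has NDOP and NOTOP, and has the maximal number of models in every uncountable power.

---

Shelah's Main Gap theorem sorts the countable complete theories into two kinds. A theory that is unsuperstable, has the dimensional order property (DOP), has the omitting types order property (OTOP), or is deep, has $2^\lambda$ models in every uncountable power $\lambda$. The models of any other theory are prime over well-founded independent trees of countable submodels, and can be counted by counting trees. See Shelah [1990], and Hart-Hrushovski-Laskowski [2000] for the list of spectra.

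Much of this survives in uncountable languages. The non-structure theorems do, and Shelah-Buechler [1989] proved that every model of a superstable theory with NDOP is minimal over an independent tree of small submodels. The difficulty is to show that the tree *determines* the model. For countable theories this comes from prime models, which are obtained from NOTOP by omitting types, and that tool is lost when the language is uncountable. Shelah [2009], Section 4, lists the Main Gap for uncountable theories as an open problem. In the same section (Problem 4.12) he asks for the Main Gap for universal classes.

We solve the case that the two problems have in common, that of universal first-order theories of arbitrary cardinality. The closest earlier results known to us concern narrower classes or narrower questions. Palyutin-Starchenko [1988] analysed Horn theories with few models, and Hart-Valeriote [1991] and Hart-Pillay-Starchenko [1993] analysed varieties; in these settings products are available. Baldwin-Shelah [1985] decomposed the models of monadically stable theories. For universal classes in general, Shelah [1987] developed a stability theory in which the free amalgam of two models is the submodel they generate. Categoricity was treated by Givant-Shelah [1994] for universal theories, and by Vasey [2017] and Hyttinen-Kangas [2018] for universal classes.

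Our method comes from Lemma 3 of Givant-Shelah [1994]. They show, by induction on $n$, that a certain generated submodel is $\Sigma_n$-elementary. If it were not, the missing witnesses could be supplied in stages, and since every submodel is a model of the theory, the result would be a model that cannot exist. They apply this to Ehrenfeucht-Mostowski models, assuming that there is only one strictly $\kappa$-generated model. We apply it to the submodel generated by two independent models, assuming only stability. Supplying the witnesses in stages then produces an order.

By a *completion* of $T$ we mean the complete theory of an infinite model of $T$. We write $I(\lambda,T)$ for the number of isomorphism types of models of $T$ of power $\lambda$, and $|T|$ for the number of formulas of the language.

**Theorem.** *Let $T$ be a universal theory in a language of any cardinality.*

(i) *If some completion of $T$ is unsuperstable, has DOP, or is deep, then $I(\lambda,T)=2^\lambda$ for every $\lambda>2^{|T|}$.*

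(ii) *Otherwise there is an ordinal $\gamma<(2^{|T|})^+$ with the following properties. Every infinite model of $T$ is generated by an independent tree of elementary submodels, each of power at most $|T|$, and the tree has depth at most $\gamma$. For every $\alpha$,*
$$I(\aleph_\alpha,T)\le\beth_\gamma(|\alpha|+|T|).$$

Part (i) is due to Shelah, and our contribution is part (ii). OTOP does not appear in the statement, and this seems to be new even for countable universal theories.

The criterion cannot be extended to all uncountable theories, even with OTOP added to the list. We shall construct a complete theory of power $\aleph_1$ that lies on the structure side of all four dividing lines and has $2^\lambda$ models in every uncountable power $\lambda$. For a second such theory, ZFC does not decide whether there are few models or many (Theorem 11). These examples do not refute the dichotomy itself, and we leave the following unsettled.

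**Problem.** *Does the Main Gap dichotomy hold in ZFC for all uncountable theories, and for universal classes that are not first-order axiomatizable? Does part* (i) *of the Theorem hold for all $\lambda>|T|$?*

The main step is to show that, when all completions of $T$ are stable, any two independent models generate an elementary submodel. Minimality over a tree then becomes generation by the tree, and the rest is counting. We assume familiarity with forking, orthogonality, regular types and domination, as presented in Shelah [1990], Baldwin [1988] or Pillay [1996]. First we fix notation and state the results that will be quoted.

Structures get German letters, and the universe of a structure gets the matching italic letter. Lower-case letters may stand for finite tuples. When a complete theory is under discussion, we work in a monster model $\mathfrak C$ of it. The submodel generated by $X$ is $\mathfrak{Sg}(X)$, and its universe is $Sg(X)$. We write $\mathfrak A\preccurlyeq_n\mathfrak C$, and call $\mathfrak A$ an *$n$-submodel*, when $\mathfrak A$ is a submodel and $\Sigma_n$-formulas with parameters in $A$ have the same truth value in both. The Tarski-Vaught argument gives the following.

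**Fact 1.** *$\mathfrak A\preccurlyeq_{n+1}\mathfrak C$ if and only if $\mathfrak A\preccurlyeq_n\mathfrak C$ and every $\Pi_n$-formula over $A$ that has a solution in $\mathfrak C$ has one in $A$. A directed union of $n$-submodels of $\mathfrak C$ is an $n$-submodel.*

We write $X\downarrow_Z Y$ for forking independence, and use its symmetry, transitivity and extension properties freely. For the next fact see Pillay [1996], Chapter 1, Section 2.

**Fact 2.** *Suppose that the theory of $\mathfrak C$ is stable and $\mathfrak M\preccurlyeq\mathfrak C$.*

(i) *Types over $M$ are stationary.*

(ii) *$X\downarrow_M Y$ if and only if every formula over $M\cup Y$ that is satisfied by a tuple from $X$ is satisfied by a tuple from $M$.*

(iii) *For each tuple $c$ and formula $\psi(u,v)$ there is a formula $\delta(v,m)$, which is a positive Boolean combination of formulas $\psi(c',v)$ with $c'$ from $M$, such that $\psi(c,e)$ and $\delta(e,m)$ are equivalent whenever $c\downarrow_M e$.*

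For superstable theories we allow imaginary elements, and an *$a$-model* is an $a$-saturated model. The theory has *DOP* if there are $a$-models $\mathfrak M_1,\mathfrak M_2$, independent over a common $a$-submodel, such that some nonalgebraic type over the $a$-prime model over $M_1\cup M_2$ is orthogonal to both $M_1$ and $M_2$. Otherwise it has *NDOP*.

Assume NDOP. Let $p$ be a regular type over an $a$-model $\mathfrak M$, let $a$ realize $p$, and let $\mathfrak M'$ be $a$-prime over $M\cup\{a\}$. The *depth* of $p$, an ordinal or $\infty$, is
$$dp(p)=\sup\{dp(q)+1: q\text{ is a regular type over }M'\text{ and }q\perp M\}.$$
It depends only on the parallelism class of $p$, so it is defined for every stationary regular type, and it is preserved by automorphisms. The theory is *shallow* if no depth is $\infty$, and *deep* otherwise (Shelah [1990], Chapter X, Section 4; Baldwin [1988], Chapter XVII).

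The following is from Shelah [1990], Theorems VIII.2.1, X.2.5 and X.5.1.

**Fact 3.** *Let $T'$ be a complete theory and $\lambda>2^{|T'|}$. If $T'$ is unsuperstable, it has $2^\lambda$ nonisomorphic models of power $\lambda$. If it is superstable and either has DOP or is deep, it has $2^\lambda$ nonisomorphic $a$-models of power $\lambda$.*

A *tree* is a nonempty set $I$ of finite sequences that is closed under initial segments, and a *subtree* is a subset that is again a tree. The root is $\langle\rangle$, and $\eta^-$ is the immediate predecessor of $\eta$. The *depth* of a node of a well-founded tree is the supremum of $\beta+1$ as $\beta$ ranges over the depths of its immediate successors. The depth of the tree is that of its root.

A family $\langle\mathfrak N_\eta:\eta\in I\rangle$ of elementary submodels of $\mathfrak C$ is an *independent tree* if, for each $\eta\ne\langle\rangle$,
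$$N_{\eta^-}\subseteq N_\eta\qquad\text{and}\qquad N_\eta\downarrow_{N_{\eta^-}}\bigcup\{N_\nu:\nu\text{ does not extend }\eta\}.$$
For a subtree $J$, set $N_J=\bigcup_{\eta\in J}N_\eta$.

A *decomposition* of a model $\mathfrak N$ of a complete theory $T'$ is an independent tree of elementary submodels of $\mathfrak N$, each of power at most $|T'|$, together with elements $a_\eta$ of $\mathfrak N_\eta^{eq}$ for $\eta\neq\langle\rangle$, such that:

(a) $p_\eta=tp(a_\eta,N_{\eta^-})$ is regular, and $a_\eta$ dominates $N_\eta$ over $N_{\eta^-}$;

(b) if $\nu$ is an immediate successor of $\eta\ne\langle\rangle$, then $p_\nu\perp N_{\eta^-}$;

(c) no proper elementary submodel of $\mathfrak N$ includes $N_I$.

**Fact 4.** *Every model of a superstable theory with NDOP, countable or not, has a decomposition.*

This is Theorem C of Shelah-Buechler [1989], applied to a maximal $\subset_{na}$-decomposition inside $\mathfrak N$. The bound on the powers can be imposed while forming this maximal decomposition: any node that could be added may be shrunk, by the Löwenheim-Skolem argument, to an $na$-submodel of power at most $|T'|$ containing its predecessor and $a_\eta$. For the independence of such a tree, see Harrington-Makkai [1985], Section 3.

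The first two lemmas are routine and do not use universality.

**Lemma 1.** *Let $\langle\mathfrak N_\eta:\eta\in I\rangle$ and $\langle\mathfrak N'_\eta:\eta\in I\rangle$ be independent trees in a stable theory. Let $f_\eta$ be an elementary map of $N_\eta$ onto $N'_\eta$, with $f_{\eta^-}\subseteq f_\eta$ for $\eta\neq\langle\rangle$. Then $\bigcup_\eta f_\eta$ extends to an isomorphism of $\mathfrak{Sg}(N_I)$ onto $\mathfrak{Sg}(N'_I)$.*

*Proof.* It suffices to show that $\bigcup_{\eta\in J}f_\eta$ is an elementary map for every finite subtree $J$. We use induction on $|J|$, the case of the root being given.

Let $\eta\ne\langle\rangle$ be a maximal node of $J$, and put $K=J-\{\eta\}$. Extend $\bigcup_{\nu\in K}f_\nu$ to an automorphism $\sigma$ of $\mathfrak C$. The images of an enumeration of $N_\eta$ under $\sigma$ and under $f_\eta$ have the same type over $N'_{\eta^-}$. Both are independent from $N'_K$ over that model. By stationarity they have the same type over $N'_K$, as required. ∎

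**Lemma 2.** *For any theory $T$ there is an ordinal $\gamma_0<(2^{|T|})^+$ such that, whenever a completion of $T$ is superstable, shallow and has NDOP, every decomposition of one of its models is well founded and has depth at most $\gamma_0$.*

*Proof.* In a superstable theory each stationary type is based on a finite set. Hence the completions in question have altogether at most $2^{|T|}$ parallelism classes of regular types, up to automorphism. The depths of these types form an initial segment of the ordinals. So they all lie below some $\gamma_0<(2^{|T|})^+$.

It remains to prove, for a given decomposition, that

(1) $dp(p_\nu)<dp(p_\eta)$ whenever $\nu$ is an immediate successor of $\eta\neq\langle\rangle$.

Choose an $a$-model $\mathfrak M$ with $N_{\eta^-}\subseteq M$ and $M\downarrow_{N_{\eta^-}}N_\eta$. Then $tp(a_\eta,M)$ is parallel to $p_\eta$, and $a_\eta$ dominates $N_\eta$ over $M$. Choose a finite tuple $d$ from $N_\eta$ over which $p_\nu$ does not fork.

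Over an $a$-model, domination implies $a$-isolation (Pillay [1996], Chapter 1, Section 4.3). Thus $d$ belongs to a model $\mathfrak M'$ that is $a$-prime over $M\cup\{a_\eta\}$. Let $q$ be the type over $M'$ parallel to $p_\nu$. Since $p_\nu\perp N_{\eta^-}$ and $N_\eta\downarrow_{N_{\eta^-}}M$, we have $q\perp M$. Therefore $dp(p_\nu)=dp(q)<dp(p_\eta)$. ∎

**Main Hypothesis.** *From here through Theorem 6, $T$ is a universal theory all of whose completions are stable, and $\mathfrak C$ is a monster model of one of them.*

We come to the central lemma. In it, $\mathfrak A$ and $\mathfrak B$ are only required to be $n$-submodels, so that the induction hypothesis can be applied repeatedly.

**Lemma 3.** *Suppose that $\mathfrak M\preccurlyeq\mathfrak C$, and that $\mathfrak A$ and $\mathfrak B$ are $n$-submodels of $\mathfrak C$ that include $M$. If $A\downarrow_M B$, then $\mathfrak{Sg}(A\cup B)\preccurlyeq_n\mathfrak C$.*

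*Proof.* We argue by induction on $n$, simultaneously for all $\mathfrak M,\mathfrak A,\mathfrak B$. There is nothing to prove for $n=0$.

Assume the lemma for $n$, and suppose that $\mathfrak M,\mathfrak A,\mathfrak B$ is a counterexample for $n+1$. Then $\mathfrak{Sg}(A\cup B)\preccurlyeq_n\mathfrak C$. By Fact 1, some $\Pi_n$-formula over $Sg(A\cup B)$ has a solution in $\mathfrak C$ but none in $Sg(A\cup B)$. Writing its parameters as terms, we obtain a $\Pi_n$-formula $\varphi(x,y,z)$, and tuples $a$ from $A$ and $b$ from $B$, such that

(1) $\varphi(x,a,b)$ has a solution in $\mathfrak C$, but none in $Sg(A\cup B)$.

We shall build a model of $T$ in which $\exists x\,\varphi(x,y,z)$ has the order property.

Take a small $\mathfrak D\preccurlyeq\mathfrak C$ that includes $A\cup B$, and expand it by predicates for $M$, $A$ and $B$. Starting from this structure, form an elementary chain
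$$\mathfrak E_k=\langle\mathfrak D_k,M_k,A_k,B_k\rangle\qquad(k<\omega)$$
in which $\mathfrak E_{k+1}$ is $|D_k|^+$-saturated. We may take the union of the $\mathfrak D_k$ to be an elementary submodel of $\mathfrak C$. For every $k$:

(2) $\mathfrak M_k\preccurlyeq\mathfrak C$; $\ \mathfrak A_k$ and $\mathfrak B_k$ are $(n+1)$-submodels of $\mathfrak C$ that include $M_k$; and $A_k\downarrow_{M_k}B_k$.

(3) $\varphi(x,a,b)$ has no solution in $Sg(A_k\cup B_k)$.

Indeed, these hold for $k=0$, and they are expressed by first-order sentences about $\mathfrak E_k$ and $a,b$. For independence, use Fact 2(ii). For (3), use one sentence for each tuple of terms.

Put $P=\bigcup_kM_k$, the universe of an elementary submodel $\mathfrak P$ of $\mathfrak C$. If a tuple from $M_j$, with $j\geq k$, satisfies a formula over $A_k$, then so does a tuple from $M_k$, because $\mathfrak E_k\preccurlyeq\mathfrak E_j$. Hence

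(4) $A_k\downarrow_{M_k}P$.

The type of $b$ over $M_j$ is finitely satisfiable in $M_j$. By saturation we can choose a tuple $b_j$ from $M_{j+1}$ with

(5) $tp(b_j,M_j)=tp(b,M_j)$.

The tuples $b$ and $b_j$ have the same type over $M_0$. By (2) and (4), each is independent from $a$ over $M_0$. Stationarity shows that $(a,b_j)$ and $(a,b)$ have the same type, so $\varphi(x,a,b_j)$ has a solution in $\mathfrak C$. When $j<k$, its parameters lie in the $(n+1)$-submodel $\mathfrak A_k$. Consequently,

(6) if $j<k$, then $\varphi(x,a,b_j)$ has a solution in $A_k$.

Next we move the $A_k$ apart. Choose successively automorphisms $\sigma_k$ of $\mathfrak C$ that fix $P$ pointwise and are such that the sets $R_k=\sigma_k(A_k)$ satisfy
$$R_k\downarrow_P\bigcup_{i<k}R_i .$$
Put $a_k=\sigma_k(a)$ and
$$\mathfrak N=\mathfrak{Sg}\Bigl(P\cup\bigcup_{k<\omega}R_k\Bigr).$$
We claim that

(7) $\mathfrak N\preccurlyeq_n\mathfrak C$.

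Let $\mathfrak N_k$ be generated by $P\cup\bigcup_{i<k}R_i$, so that $\mathfrak N_0=\mathfrak P$. By (4), $R_k\downarrow_{M_k}P$, and transitivity gives $R_k\downarrow_{M_k}N_k$. The set $R_k$ is the universe of an $n$-submodel, and both $R_k$ and $N_k$ include $M_k$. So if $\mathfrak N_k\preccurlyeq_n\mathfrak C$, the induction hypothesis yields $\mathfrak N_{k+1}\preccurlyeq_n\mathfrak C$. Now (7) follows by taking the union.

We shall prove that

(8) $\mathfrak N\models\exists x\,\varphi(x,a_k,b_j)$ if and only if $j<k$.

By (7), $\varphi$ has the same meaning in $\mathfrak N$ as in $\mathfrak C$. If $j<k$, apply $\sigma_k$ to the solution given by (6). This gives a solution of $\varphi(x,a_k,b_j)$ in $R_k$.

Now let $j\ge k$, and suppose that $N$ contains a solution. It has the form $\tau(c,e,f)$, where $\tau$ is a tuple of terms, $c$ is from $R_k$, $e$ is from $P$, and $f$ is from $\bigcup_{i\ne k}R_i$. The sets $R_i$ are independent over $P$, so $f\downarrow_PR_k$. By Fact 2(ii) we can replace $f$ by a tuple from $P$ and still have a solution. Absorb that tuple into $e$, and apply $\sigma_k^{-1}$. After renaming, we have $c$ from $A_k$ and $e$ from $P$ with

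(9) $\mathfrak C\models\varphi(\tau(c,e),a,b_j)$.

Apply Fact 2(iii) to the model $\mathfrak M_k$, the tuple $(c,a)$, and the $\Pi_n$-formula $\varphi(\tau(u,v),y,z)$, taking $(u,y)$ as the first block of variables. Positive Boolean combinations of $\Pi_n$-formulas are again $\Pi_n$. We therefore get a $\Pi_n$-formula $\delta(v,z,m)$, with $m$ from $M_k$, such that

(10) $\varphi(\tau(c,e'),a,b')$ and $\delta(e',b',m)$ are equivalent whenever $(c,a)\downarrow_{M_k}(e',b')$.

By (4), (9) and (10), $\delta(e,b_j,m)$ holds. Since $j\ge k$, the tuple $m$ lies in $M_j$. So (5) shows that $\delta(v,b,m)$ has a solution in $\mathfrak C$. Its parameters lie in the $(n+1)$-submodel $\mathfrak B_k$, and hence it has a solution $e'$ in $B_k$. But $A_k\downarrow_{M_k}B_k$, so (10) gives
$$\mathfrak C\models\varphi(\tau(c,e'),a,b).$$
This contradicts (3), and (8) is proved.

As $T$ is universal, $\mathfrak N$ is a model of $T$. By (8) its theory is unstable, contrary to the Main Hypothesis. ∎

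**Theorem 4.** *Two elementary submodels of $\mathfrak C$ that are independent over a common elementary submodel generate an elementary submodel. More generally, $\mathfrak{Sg}(N_I)\preccurlyeq\mathfrak C$ for every independent tree $\langle\mathfrak N_\eta:\eta\in I\rangle$.*

*Proof.* The first assertion is Lemma 3 for all $n$. For the second, Fact 1 reduces us to finite $I$, and we use induction on $|I|$. Let $\eta\neq\langle\rangle$ be a maximal node and $J=I-\{\eta\}$. Then $\mathfrak{Sg}(N_J)$ is an elementary submodel. It includes $N_{\eta^-}$ and is independent from $N_\eta$ over $N_{\eta^-}$. Apply the first assertion. ∎

In particular, prime models over independent trees exist, whatever the cardinality of the language. It would not be enough to assume that the theory of $\mathfrak C$ alone is stable: the ring generated by two independent algebraically closed fields need not even be a field. For countable superstable theories with NDOP, the existence of prime models over pairs is equivalent to NOTOP (see Hart-Hrushovski-Laskowski [2000], Section 2). This explains the absence of OTOP from our criterion.

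**Theorem 5.** *Let $\mathfrak N$ be an infinite model of $T$ whose theory is superstable with NDOP. Then $\mathfrak N$ has a decomposition, and is generated by each of its decompositions.*

*Proof.* Existence is Fact 4. By Theorem 4, the submodel generated by a decomposition is an elementary submodel of $\mathfrak N$. By condition (c) it is all of $\mathfrak N$. ∎

**Theorem 6.** *Let $\gamma_0$ be as in Lemma 2, and put $\gamma=1+\gamma_0+1$. Consider the infinite models of $T$ whose theories are superstable, shallow and have NDOP. Up to isomorphism, at most $\beth_\gamma(|\alpha|+|T|)$ of them are generated by $\aleph_\alpha$ or fewer elements.*

*Proof.* Let $\mathfrak N$ be such a model, generated by at most $\aleph_\alpha$ elements, and fix a decomposition. By Theorem 5, each generator lies in $Sg(N_J)$ for a finite subtree $J$. Hence $\mathfrak N$ is generated by a subtree with at most $\aleph_\alpha$ nodes. This subtree has depth at most $\gamma_0$.

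For a node $\eta$ of length $r$, enumerate $N_\eta$, with repetitions allowed, in order type $|T|\cdot(r+1)$. Do this so that each enumeration extends that of the preceding node. Label $\eta$ with the complete type of its enumeration. There are at most $2^{|T|}$ possible labels, and the label of the root determines the theory of $\mathfrak N$. By Lemma 1,

(1) the isomorphism type of the labelled subtree determines that of $\mathfrak N$.

Put $\mu=|\alpha|+2^{|T|}$. Let $t(\beta)$ be the number of isomorphism types of trees of depth at most $\beta$, with at most $\aleph_\alpha$ nodes, labelled from our set of labels. We show by induction that

(2) $t(\beta)\le\beth_{\beta+1}(\mu)$.

By the induction hypothesis there are at most $\beth_\beta(\mu)$ types of depth less than $\beta$. A tree of depth at most $\beta$ is determined by the label of its root and by the number of times each of those types occurs immediately above the root. There are at most $\mu$ cardinals $\le\aleph_\alpha$. Thus
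$$t(\beta)\le\mu\cdot\mu^{\beth_\beta(\mu)}=\beth_{\beta+1}(\mu).$$

Since $\mu\le\beth_1(|\alpha|+|T|)$, the result follows from (1) and (2). ∎

The Theorem of the introduction is now proved. Part (i) is Fact 3. Under the assumption of part (ii) the Main Hypothesis holds, and we apply Lemma 2 and Theorems 5 and 6.

The proof also gives the Main Gap for a single complete theory $T'$ of any cardinality, provided that every submodel of a model of $T'$ has a stable theory. One applies Fact 3 to $T'$, and Theorems 5 and 6 to the set of universal consequences of $T'$.

We now drop the Main Hypothesis and turn to the examples. Ulrich [2018] attached $\mathbb Z_2$-torsors to a ladder system in order to obtain a unique atomic model that is not constructible. We place a configuration of that kind over every pair from an infinite set. Coding by torsors over tuples goes back to Hart-Shelah [1990].

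Fix an infinite set $X$ and a family $\mathcal A$ of countably infinite subsets of $X$, any two of which have finite intersection. We say that $\mathcal A$ has the *uniformization property* if, for any functions $c_A:A\to\mathbb Z_2$ ($A\in\mathcal A$), there is an $f:X\to\mathbb Z_2$ that agrees with each $c_A$ at all but finitely many points of $A$.

**Definition 7.** *The theory $T_{\mathcal A}$ has sorts $U$, $G$, $F_x$ for $x\in X$, and $P_A$ for $A\in\mathcal A$. Its axioms say the following.*

(i) *$U$ is infinite. $G$ is a vector space over $\mathbb Z_2$, with constants $e_x$ and linear functionals $\ell_x$ for $x\in X$, the latter given by predicates for their kernels. Moreover, $\ell_x(e_y)=1$ exactly when $x=y$.*

(ii) *Each $F_x$ and each $P_A$ has a projection onto $U^2$. For $w\in U^2$, the fibre $F_x(w)$ has two elements, and $G$ acts simply transitively on the fibre $P_A(w)$.*

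(iii) *For $x\in A$ there is a function $\pi_{A,x}:P_A\to F_x$ that commutes with the projections. It satisfies $\pi_{A,x}(g+p)=\pi_{A,x}(p)$ exactly when $\ell_x(g)=0$.*

One can obtain a one-sorted theory by using predicates for the sorts and graphs for the functions. This adds one cardinal invariant, the number of elements lying in no sort, and affects none of the conclusions.

Choose a base point in every fibre of a model. The model then takes the form $\mathfrak N(U,G,c)$, where $c$ is a family of functions $c_{A,w}:A\to\mathbb Z_2$, and
$$F_x=U^2\times\mathbb Z_2,\qquad P_A=U^2\times G,\qquad \pi_{A,x}(w,g)=(w,\ \ell_x(g)+c_{A,w}(x)).$$
Conversely, every choice of $U$ and $G$ satisfying (i), and of $c$, gives a model. Call a model *standard* if it is isomorphic to one with $c=0$.

Let $\mathcal A'\subseteq\mathcal A$ and $\bigcup\mathcal A'\subseteq X'\subseteq X$. A *trivialization of $c$ over* $(\mathcal A',X')$ consists of functions $f_w:X'\to\mathbb Z_2$ and elements $g_{A,w}\in G$, for $w\in U^2$ and $A\in\mathcal A'$, such that
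$$c_{A,w}(x)=f_w(x)+\ell_x(g_{A,w})\qquad\text{for all }x\in A.$$
It determines a map $h$ that is the identity on $U$ and $G$, and is given by
$$h(w,i)=(w,i+f_w(x))\ \text{ on }F_x\ \ (x\in X'),\qquad h(w,g)=(w,g+g_{A,w})\ \text{ on }P_A\ \ (A\in\mathcal A').$$
Substitution shows that $h$ is an isomorphism between the restrictions of $\mathfrak N(U,G,c)$ and $\mathfrak N(U,G,0)$ to these sorts. In particular, a trivialization over $(\mathcal A,X)$ makes the model standard.

**Lemma 8.** *For any finite set of sorts there is a map from $\mathfrak N(U,G,c)$ to $\mathfrak N(U,G,0)$ that is defined on those sorts and preserves all formulas of $L_{\infty\omega}$. The theory $T_{\mathcal A}$ is complete.*

*Proof.* Consider the trivializations for which $\mathcal A'$ and $X'-\bigcup\mathcal A'$ are finite. The empty one is among them. Each can be extended to a further point $x\notin X'$, by setting $f_w(x)=0$.

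Each can also be extended to a further set $A\notin\mathcal A'$. Indeed, $A\cap X'$ is finite, so we can choose $g_{A,w}$ to be a sum of constants $e_x$ that makes the required equation true on $A\cap X'$. The equation then defines $f_w$ on $A-X'$. The associated maps $h$ therefore form a back-and-forth system, which proves the first assertion.

Any two models have elementary extensions in which $U$ and $G$ all have one and the same large power. By the first assertion it suffices, for completeness, to compare two standard models of this kind. A finite sublanguage mentions a finite set $X_0$ of indices $x$. The space $G$ is the direct sum of the span of $\{e_x:x\in X_0\}$ and of $\bigcap_{x\in X_0}\ker\ell_x$, and the latter has the same dimension in both models. So the two reducts to this sublanguage are isomorphic. ∎

Recall that a theory has *OTOP* if there is a type $p(x,y,z)$, in finitely many variables, with the following property. For every $\lambda$ and every binary relation $E$ on $\lambda$, some model contains tuples $d_i$ ($i<\lambda$) such that $p(x,d_i,d_j)$ is realized in it exactly when $iEj$.

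**Lemma 9.** *$T_{\mathcal A}$ is superstable and shallow, and has NDOP and NOTOP.*

*Proof.* Define $\rho:G\to\mathbb Z_2^X$ by $\rho(g)(x)=\ell_x(g)$. The vectors $\rho(e_x)$ are linearly independent, so $\ker\rho$ has a complement $H$ in $G$ that contains every $e_x$. As $\rho$ maps $H$ isomorphically onto $\rho(G)$, we see that

(1) a standard model is determined, up to isomorphism, by $|U|$, by the subspace $\rho(G)$, and by the dimension of $\ker\rho$.

In an $\omega$-saturated model $\rho$ is onto, so we may trivialize with $f_w=0$. Hence

(2) $\omega$-saturated models are standard, and there are at most $|\alpha|+\omega$ of them in power $\aleph_\alpha$.

Let $B$ be a basis of $\ker\rho$ in a standard model. Any permutation of $U$, together with any permutation of $B$, induces an automorphism fixing $H$ pointwise. Each finite tuple of the model is described by a finite sequence of distinct elements of $U\cup B$ and by a *pattern*. The pattern records the sorts, the components in $H$ and in $\mathbb Z_2$, and the way in which the members of the sequence are used. Since $|\mathcal A|\le2^{|X|}$, there are at most $2^{|X|}$ patterns.

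It follows that over a set of power $\lambda\ge2^{|X|}$ there are at most $\lambda$ orbits of finite tuples. Applying this in a $\lambda^+$-saturated model, we see that $T_{\mathcal A}$ is stable in all such $\lambda$, and so is superstable. By (2) and Fact 3, it has NDOP and is shallow.

If it had OTOP, a formula of $L_{\infty\omega}$ would linearly order a sequence $\langle d_i:i<(2^{|X|})^+\rangle$ of tuples of the same sorts in some model. By Lemma 8 we could take the model to be standard. The $\Delta$-system lemma then gives $i<j$ such that $d_i$ and $d_j$ have the same pattern, and their sequences from $U\cup B$ agree in certain positions and are otherwise disjoint. Some automorphism exchanges $d_i$ and $d_j$, which is impossible. ∎

**Theorem 10.** *If $\mathcal A$ has the uniformization property, then*
$$I(\aleph_\alpha,T_{\mathcal A})\le|\alpha|+2^{2^{|X|}}\qquad\text{for every }\alpha.$$
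*If it does not, then $I(\lambda,T_{\mathcal A})=2^\lambda$ for every $\lambda\ge|X|+|\mathcal A|$.*

*Proof.* Assume the uniformization property, and consider a model $\mathfrak N(U,G,c)$. For each $w$, choose $f_w$ uniformizing $\langle c_{A,w}:A\in\mathcal A\rangle$. Let $g_{A,w}$ be the sum of the $e_x$ over the finitely many $x\in A$ at which $f_w$ and $c_{A,w}$ differ. This is a trivialization over $(\mathcal A,X)$. So every model is standard, and the bound follows from (1) in the proof of Lemma 9.

Now assume that $\langle c_A:A\in\mathcal A\rangle$ cannot be uniformized. Let $U=\lambda$, and let $G$ have the $e_x$ as a basis, so that every $\rho(g)$ has finite support. For $E\subseteq U^2$, let $\mathfrak N_E$ be the model in which $c_{A,w}=c_A$ for $w\in E$, and $c_{A,w}=0$ for $w\notin E$. It has power $\lambda$. Consider the following property of a pair $w$:

(1) there are $s_x\in F_x(w)$, for $x\in X$, such that for each $A\in\mathcal A$ some $p\in P_A(w)$ satisfies $\pi_{A,x}(p)=s_x$ for all $x\in A$.

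If $w\notin E$, then (1) holds with $s_x=(w,0)$ and $p=(w,0)$. Suppose that $w\in E$ and that (1) holds, with $s_x=(w,f(x))$. Then for each $A$ there is a $g$ with $f(x)=\ell_x(g)+c_A(x)$ on $A$. Thus $f$ uniformizes the $c_A$, a contradiction.

So (1) holds exactly when $w\notin E$. Isomorphisms preserve (1), and hence $\mathfrak N_E$ determines $\langle\lambda,E\rangle$ up to isomorphism. There are $2^\lambda$ nonisomorphic binary relations on $\lambda$. ∎

**Theorem 11.** *There are complete theories $T_1$ and $T_2$ of power $\aleph_1$, both superstable and shallow, with NDOP and NOTOP, such that:*

(i) *$I(\lambda,T_1)=2^\lambda$ for every uncountable $\lambda$;*

(ii) *if $2^{\aleph_0}<2^{\aleph_1}$, then $I(\lambda,T_2)=2^\lambda$ for every uncountable $\lambda$, whereas under Martin's Axiom with $2^{\aleph_0}>\aleph_1$ we have $I(\aleph_\alpha,T_2)\le|\alpha|+2^{2^{\aleph_1}}$ for every $\alpha$.*

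*Proof.* Luzin [1947] constructed an almost disjoint family $\mathcal A$ of $\aleph_1$ infinite subsets of $\omega$ in which no two disjoint uncountable subfamilies can be separated. That is, no set almost includes every member of the first subfamily and is almost disjoint from every member of the second. Split $\mathcal A$ into two uncountable parts, and let $c_A$ be constantly $0$ on the members of one part and constantly $1$ on the members of the other. These functions cannot be uniformized. Take $T_1=T_{\mathcal A}$.

For $T_2$, let $X=\omega_1$, and let $\mathcal A$ consist of one cofinal subset of order type $\omega$ from each countable limit ordinal. By Devlin-Shelah [1978], such a family has the uniformization property under Martin's Axiom with $2^{\aleph_0}>\aleph_1$, and lacks it if $2^{\aleph_0}<2^{\aleph_1}$.

In both cases Lemmas 8 and 9 and Theorem 10 finish the proof. ∎

Either behaviour of $T_2$ can be forced without collapsing $\omega_1$. So among arbitrary theories of power $\aleph_1$, no dividing line that is absolute under such forcing separates few models from many. Among universal theories, superstability, NDOP and shallowness suffice in every cardinality.
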